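# Asymptotic smoothness and asymptotic convexity are not coarse Lipschitz invariants of reflexive Banach spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a Banach space with no equivalent asymptotically uniformly smooth norm can coarse Lipschitz embed into a reflexive asymptotically uniformly smooth space. This answers a problem of Godefroy, Lancien and Zizler. We also construct two uniformly homeomorphic reflexive spaces of which exactly one has an equivalent asymptotically uniformly convex norm, and prove that this cannot happen in nontrivial type. Finally, a separable reflexive space is asymptotic-$c_0$ if and only if it does not equi-coarsely contain the Hamming graphs. In particular, these graphs embed into $T^*(T^*)$.

## 1. Introduction

All spaces are real. A map $f:X\to Y$ is a *coarse Lipschitz embedding* if, for some $C$,
$$C^{-1}\|x-y\|-C\le\|f(x)-f(y)\|\le C\|x-y\|+C\qquad(x,y\in X).$$
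Uniform homeomorphisms between Banach spaces are examples. A class is *coarse Lipschitz rigid* if it contains every Banach space that coarse Lipschitz embeds into one of its members.

With $E$ ranging over the closed finite-codimensional subspaces of $X$, put
$$\bar\rho_X(t)=\sup_{x\in S_X}\inf_E\sup_{y\in S_E}\|x+ty\|-1,\qquad \bar\delta_X(t)=\inf_{x\in S_X}\sup_E\inf_{y\in S_E}\|x+ty\|-1.$$
The space is *asymptotically uniformly smooth* (AUS) if $\bar\rho_X(t)=o(t)$, and *asymptotically uniformly convex* (AUC) if $\bar\delta_X(t)>0$ for $t>0$. It is $p$-AUS if $\bar\rho_X(t)\le Ct^p$, and $q$-AUC if $\bar\delta_X(t)\ge ct^q$, for $t\le1$. The words *AUS-able* and *AUC-able* refer to equivalent norms. By [KOS], a separable reflexive $X$ is AUS-able if and only if its Szlenk index satisfies $\mathrm{Sz}(X)\le\omega$. It is AUC-able if and only if $\mathrm{Sz}(X^*)\le\omega$.

Whether these two properties are visible in the large-scale metric structure is a basic question of the Kalton program; see [BL].

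### Smoothness

AUS-ability is preserved by uniform homeomorphisms [GKL], although $p$-AUS-ability for a fixed $p$ is not [K2]. For embeddings one restricts to reflexive targets, since $c_0$ is Lipschitz universal [Ah].

A space that coarse Lipschitz embeds into a reflexive AUS space satisfies the Kalton–Randrianarivony concentration inequalities [KR] and is reflexive [BKL]. Two subclasses of the reflexive AUS-able spaces are known to be rigid: those that are also AUC-able [BKL], and those that are asymptotic-$c_0$ [BLMS1].

Problem 2 of [GLZ], restated in [BLMS2, Problem 5.8] and [F2], asks whether the whole class is rigid. Fovelle [F2] showed that the concentration inequalities do not bound the Szlenk index, and left the embedding problem open. The answer is negative.

**Theorem A.**

1. *There is a reflexive space with a 1-unconditional basis that is not AUS-able and coarse Lipschitz embeds into the reflexive 2-AUS space $\big(\bigoplus_{n\ge2}\ell_n\big)_{\ell_2}$.*
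2. *For every $1<p<\infty$ and every countable ordinal $\alpha$, some separable reflexive space $X$ with $\mathrm{Sz}(X)>\alpha$ coarse Lipschitz embeds into a separable reflexive $p$-AUS space.*

### Convexity

Kalton [K3] proved that coarse Lipschitz embeddings into AUC spaces force lower estimates on spreading models. AUC-ability itself passes to the domain when the domain is reflexive and has an unconditional asymptotic structure [B+]. In general, it is not even preserved by uniform homeomorphisms between reflexive spaces.

**Theorem B.** *For every $1<q<\infty$ and every countable ordinal $\alpha$, there are uniformly homeomorphic separable reflexive spaces $Y$ and $Z$ such that $Y$ is $q$-AUC and $\mathrm{Sz}(Z^*)>\alpha$. For $\alpha\ge\omega$, the space $Z$ is not AUC-able.*

Nontrivial type restores rigidity, without any unconditionality assumption.

**Theorem C.** *The class of separable reflexive AUC-able spaces of nontrivial type is coarse Lipschitz rigid.*

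Write $c_X(M)$ for the infimal distortion of a bi-Lipschitz embedding of $M$ into $X$. If $X$ coarse Lipschitz embeds into $Y$, rescaling gives $c_Y(M)\le Cc_X(M)$ for all uniformly discrete $M$. Theorems A and B therefore rule out characterizations by forbidden graphs.

**Corollary.** *There is no family $(M_i)$ of uniformly discrete metric spaces such that a separable reflexive space $X$ is AUS-able if and only if $\sup_ic_X(M_i)=\infty$. The same holds for AUC-ability.*

### Asymptotic-$c_0$ spaces

For asymptotic-$c_0$ spaces such a characterization does exist, even in the coarse category. Let $\mathsf Q$ be the set of finite subsets of $\mathbb N$ with the metric $|A\triangle B|$. The Johnson graph $\mathsf J_k$ consists of the $k$-subsets with half this metric. The Hamming graph $\mathsf H_k$ consists of the increasing $k$-tuples with the Hamming metric.

The graphs $\mathsf H_k$ do not equi-coarsely embed into reflexive asymptotic-$c_0$ spaces [BLMS1]. In the other direction, $\mathsf Q$ coarsely embeds whenever some normalized weakly null sequence has a spreading model other than $c_0$ [BLS]. The characterization in [BLMS2] uses uncountably many Hamming-type metrics, and that paper asks whether the Hamming graphs alone suffice. They do.

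**Theorem D.** *The cube $\mathsf Q$ coarsely embeds into every separable Banach space that is not asymptotic-$c_0$. Consequently, for separable reflexive $X$ the following are equivalent:*

1. *$X$ is not asymptotic-$c_0$;*
2. *$\mathsf Q$ coarsely embeds into $X$;*
3. *the Johnson graphs equi-coarsely embed into $X$;*
4. *the Hamming graphs equi-coarsely embed into $X$.*

Let $T^*$ be Tsirelson's original space. Since $T^*(T^*)$ is not asymptotic-$c_0$, Theorem D answers [BLMS2, Problem 5.1] negatively. It also answers [F1, Problem 6] positively for separable spaces.

## 2. Preliminaries

In estimates involving two vectors $x,y$, we write $R=\|x\|+\|y\|$.

### Trees and the Szlenk index

Finite sequences of integers are ordered by extension $\preceq$, and $sn$ denotes $s$ followed by $n$. Put $\Gamma_0=\{\emptyset\}$. For countable $\alpha>0$, choose a nondecreasing sequence $\alpha_n<\alpha$ with $\sup_n(\alpha_n+1)=\alpha$, constant if $\alpha$ is a successor. Let $\Gamma_\alpha$ consist of $\emptyset$ and a copy of $\Gamma_{\alpha_n}$ rooted at $(n)$, for each $n$. Thus $\Gamma_k=\mathbb N^{\le k}$. For $\Gamma=\Gamma_\alpha$, the set $\Gamma(s)=\{t\in\Gamma:t\succeq s\}$ is a copy of some $\Gamma_\beta$.

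The $\theta$-derivation of a weak\* compact set removes all relatively weak\* open subsets of diameter at most $\theta$. The index $\mathrm{Sz}(E)$ is the supremum over $\theta>0$ of the first ordinal at which the iterated derivation of $B_{E^*}$ is empty. By compactness, $\mathrm{Sz}(E)>\omega$ exactly when, for some $\theta$, all finite derived sets are nonempty.

**Lemma 2.1.** *Let $(v_s)_{s\in\Gamma_\alpha}\subset B_{E^*}$ satisfy $v_{sn}\to v_s$ weak\* and $\|v_{sn}-v_s\|\ge1$ at every nonterminal $s$. Then $v_\emptyset$ lies in the $\alpha$-th $\frac12$-derived set of $B_{E^*}$. In particular, $\mathrm{Sz}(E)>\alpha$.*

*Proof.* By induction, $v_{(n)}$ lies in the $\alpha_m$-th derived set for all $n\ge m$. Hence $v_\emptyset$ lies in the $(\alpha_m+1)$-st derived set for every $m$. ∎

### Two classes of target spaces

For $1<p<\infty$, let $\mathsf S_p$ be the class of separable reflexive spaces in which
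$$\lim\|y+y_n\|^p\le\|y\|^p+\lim\|y_n\|^p$$
whenever $(y_n)$ is weakly null and the limits exist. Define $\mathsf C_p$ by the reverse inequality. Both classes contain the finite-dimensional spaces and pass to closed subspaces. It is standard that their members are $p$-AUS and $p$-AUC, respectively.

**Lemma 2.2.** *The class $\mathsf S_p$ is closed under countable $\ell_r$-sums with $p\le r<\infty$, and under finite $\ell_\infty$-sums. The class $\mathsf C_p$ is closed under countable $\ell_r$-sums with $1<r\le p$, and under finite $\ell_1$-sums.*

*Proof.* By approximation, assume that $y$ has finitely many nonzero coordinates. Group the remaining coordinates into one summand, where the required inequality is a trivial equality. Pass to a subsequence along which all relevant coordinate norms converge. Now use the triangle inequality in $\ell_{r/p}$ if $r\ge p$, and its reverse for nonnegative vectors if $r\le p$. ∎

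### Gluing

The next lemma is the usual gluing over annuli; see [BL].

**Lemma 2.3.** *Suppose that $g_n:X\to Y_n$, $n\ge0$, satisfy $g_n(0)=0$ and*
$$\|g_nx-g_ny\|\le C(\|x-y\|+2^{-n}R),\qquad \|x-y\|\le C(\|g_nx-g_ny\|+2^{-n}R).$$
*Then $X$ coarse Lipschitz embeds into $(\mathbb R\oplus\bigoplus_nY_n)_{\ell_p}$.*

*Proof.* Let $(\lambda_n)$ be the piecewise affine partition of unity on $[0,\infty)$ with $\lambda_n(2^m)=\delta_{nm}$ and $\lambda_0=1$ on $[0,1]$. Then $\mathrm{Lip}(\lambda_n)\le2^{1-n}$. Put
$$f(x)=\big(\|x\|,(\lambda_n(\|x\|)g_nx)_n\big).$$
We have $\|g_nx\|\le2C\|x\|$, so $\|f(x)\|\le(1+2C)\|x\|$.

Assume $\|y\|\le\|x\|$. If $\|y\|\le\|x\|/2$, both $\|x-y\|$ and $\|f(x)-f(y)\|$ are comparable to $\|x\|$.

Otherwise at most four indices $n$ contribute. For each of them, $\|y\|\le2^{n+1}$ and $2^{-n}R\le6$. The $Y_n$-coordinate of $f(x)-f(y)$ is therefore within $8C(\|x\|-\|y\|)$ of $\lambda_n(\|x\|)(g_nx-g_ny)$. This gives the upper estimate.

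For the lower estimate, choose $n$ with $\lambda_n(\|x\|)\ge\frac12$. Since $\|x\|-\|y\|\le\|f(x)-f(y)\|$, we get
$$\|x-y\|\le 2C(1+8C)\|f(x)-f(y)\|+6C.\qquad∎$$

## 3. Proof of Theorem A

Let $\Gamma=\Gamma_\alpha$. For $h:\Gamma\to[0,\infty]$, put
$$|h|_r=\sup_A\Big(\sum_{s\in A}h(s)^r\Big)^{1/r},$$
where $A$ ranges over the antichains. For Banach spaces $(Y_s)_{s\in\Gamma}$, let $\mathcal A_r(Y_s)$ be the space of families $(y_s)$ with finite norm $|(\|y_s\|)_s|_r$. Isometrically,
$$\mathcal A_r(Y_s)_{s\in\Gamma}=Y_\emptyset\oplus_\infty\Big(\bigoplus_n\mathcal A_r(Y_s)_{s\in\Gamma((n))}\Big)_{\ell_r}.$$
Lemma 2.2 and induction on $\alpha$ give
$$\mathcal A_r(Y_s)\in\mathsf S_p\quad\text{if }p\le r<\infty\text{ and all }Y_s\in\mathsf S_p.\tag{3.1}$$

For $x:\Gamma\to\mathbb R$, define the mass above $s$ by
$$m_s(x)=\sup_{t\succeq s}\sum_{s\preceq u\preceq t}|x(u)|.$$

In the next lemma, the mass above a node is used as the amplitude of bump functions that record the coordinates below it. The bumps are of the kind used by Aharoni [Ah]. What matters is that the constants 3 and 5 depend on neither $K$ nor $\alpha$.

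**Lemma 3.1.** *Let $X$ be a normed space of functions on $\Gamma$ such that, for some $K\ge1$,*
$$m_\emptyset(x)\le\|x\|,\qquad |(m_s(x))_s|_p\le K\|x\|.$$
*For every $\varepsilon>0$ there are $Y\in\mathsf S_p$ and $g:X\to Y$ with $g(0)=0$ and*
$$\|gx-gy\|\le3\|x-y\|+\varepsilon R,\qquad m_\emptyset(x-y)\le5\|gx-gy\|+\varepsilon R.$$
*If $\alpha$ is finite, one can take $Y=\ell_r$ for any sufficiently large $r$.*

*Proof.* Put $\delta=\varepsilon/4$. Let $x_{<s}\in\ell_1^{|s|}$ be the restriction of $x$ to the strict predecessors of $s$. Choose a finite $\delta$-net $\mathcal N_s$ in the unit ball of $\ell_1^{|s|}$, depending only on $|s|$. Define
$$g_{s,z}(x)=\Big(m_s(x)-\big\|x_{<s}-\|x\|z\big\|_1\Big)_+\qquad(z\in\mathcal N_s).$$
Let $g_s(x)$ be the vector with coordinates $x(s)$ and $g_{s,z}(x)$, $z\in\mathcal N_s$. At the root, add the coordinate $\|x\|$. Regard $g_s(x)$ as an element of a finite-dimensional $\ell_\infty$-space $Y_s$, and put $g=(g_s)_s$.

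*Upper estimate.* Since $m_s(h)+\|h_{<s}\|_1\le m_\emptyset(h)$ for every $h$,
$$\|g_sx-g_sy\|\le2\|x-y\|.$$
Also $\|g_sx\|\le m_s(x)$ for $s\ne\emptyset$, and $\|g_\emptyset x\|\le\|x\|$. Thus $|(\|g_sx-g_sy\|)_s|_p\le KR$. In $\mathcal A_r(Y_s)$, with $r>p$, it follows that
$$\|gx-gy\|\le(2\|x-y\|)^{1-p/r}(KR)^{p/r}\le2\|x-y\|+\tfrac prKR.$$
Take $r$ large and use (3.1).

If $\alpha=k$ is finite, then $\Gamma$ is a union of $k+1$ antichains, and $\dim Y_s\le N$ for some $N$ independent of $r$. The $\ell_r$-norm of all coordinates is at most $((k+1)N)^{1/r}$ times the $\mathcal A_r$-norm. This factor tends to 1, so we may use $\ell_r$ instead.

*Lower estimate.* Put $d=\|gx-gy\|$. Every scalar coordinate of $gx-gy$ has modulus at most $d$. Call $s$ *heavy* if
$$\max(m_s(x),m_s(y))>d+\delta R.$$

Suppose $s$ is heavy and, say, $m_s(x)\ge m_s(y)$. Choose $z\in\mathcal N_s$ with $\big\|x_{<s}-\|x\|z\big\|_1\le\delta R$. Then
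$$g_{s,z}(y)\ge g_{s,z}(x)-d\ge m_s(x)-\delta R-d>0,$$
and hence $\big\|y_{<s}-\|y\|z\big\|_1\le d+\delta R$. We also have $\big|\|x\|-\|y\|\big|\le d$ and $|x(s)-y(s)|\le d$. Therefore
$$\sum_{u\preceq s}|x(u)-y(u)|\le3d+2\delta R.$$

On any path from the root, the heavy nodes form an initial segment. If $t$ is the first node that is not heavy, the sum of $|x-y|$ over the rest of the path is at most $m_t(x)+m_t(y)\le2d+2\delta R$. Thus $m_\emptyset(x-y)\le5d+4\delta R$. ∎

**Proof of Theorem A(1).** Let $X_k$ be $\ell_2(\Gamma_k)$ with the norm $\max(\|x\|_2,m_\emptyset(x))$. Since
$$m_s(x)\le\sqrt{k+1}\,\|x|_{\Gamma_k(s)}\|_2,$$
this norm is equivalent to the Hilbert norm, and Lemma 3.1 applies with $p=2$ and $K=\sqrt{k+1}$.

The space $X=(\bigoplus_kX_k)_{\ell_2}$ is reflexive and has a 1-unconditional basis. For each $k$, the functionals $v_s=\sum_{u\preceq s}e_u^*$, $s\in\Gamma_k$, satisfy Lemma 2.1 in $X^*$. Thus $\mathrm{Sz}(X)>\omega$.

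For each $n$ and $k$, take $g_{n,k}:X_k\to\ell_{r(n,k)}$ from Lemma 3.1 with $\varepsilon=2^{-n}$. Choose the exponents $r(n,k)$ to be distinct integers greater than 2. By Minkowski's inequality, the maps
$$g_n:X\to\Big(\bigoplus_k\ell_2(\Gamma_k)\oplus_2\ell_{r(n,k)}\Big)_{\ell_2},\qquad g_n((x_k)_k)=(x_k,g_{n,k}x_k)_k,$$
satisfy Lemma 2.3 with $C=5$. After collecting the Hilbert summands, the resulting target is a subspace of $(\bigoplus_{n\ge2}\ell_n)_{\ell_2}\in\mathsf S_2$. ∎

**Proof of Theorem A(2).** Let $X$ consist of the functions on $\Gamma_\alpha$ with
$$\|x\|=|(m_s(x))_s|_p<\infty.$$
This is an $\ell_p$-Baire sum [AD]; such spaces also occur in [F2]. Let $X_s$ be the corresponding space on $\Gamma(s)$, and write $\|x\|_s$ for the norm of $x|_{\Gamma(s)}$ in $X_s$. Then
$$\|x\|=\max\big(m_\emptyset(x),\|(\|x\|_{(n)})_n\|_p\big),\qquad |x(\emptyset)|\le m_\emptyset(x)\le|x(\emptyset)|+\sup_n\|x\|_{(n)}.$$
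So $X$ is isomorphic to $\mathbb R\oplus(\bigoplus_nX_{(n)})_{\ell_p}$. By induction, it is separable and reflexive.

We have $\|e_s\|=1$ and $\sum_n|x(sn)|^p\le\|x\|^p$. Hence the functionals $v_s=\sum_{u\preceq s}e_u^*$ satisfy Lemma 2.1, and $\mathrm{Sz}(X)>\alpha$.

Given $\varepsilon$, apply Lemma 3.1 to each $X_s$, obtaining $g^s:X_s\to Y^s$. Define
$$G(x)=\big(g^s(x|_{\Gamma(s)})\big)_s\in\mathcal A_p(Y^s).$$
The target belongs to $\mathsf S_p$ by (3.1). A union of antichains lying above pairwise incomparable nodes is an antichain, so $|(\|x\|_s)_s|_p=\|x\|$. Applying $|\cdot|_p$ to the estimates for the maps $g^s$ gives
$$\|Gx-Gy\|\le3\|x-y\|+\varepsilon R,\qquad \|x-y\|\le5\|Gx-Gy\|+\varepsilon R.$$
Lemmas 2.3 and 2.2 finish the proof. ∎

## 4. Proof of Theorem B

For $0\le\varepsilon\le1$, call $\Phi$ a *$(C,\varepsilon)$-map* if it is positively homogeneous and
$$\|\Phi x-\Phi y\|\le C(\|x-y\|+\varepsilon R).$$
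A coordinatewise $\ell_q$-sum of $(C,\varepsilon)$-maps is a $(C,\varepsilon)$-map. The composition of a $(C,\varepsilon)$-map and a $(C',\varepsilon)$-map is a $(3CC',\varepsilon)$-map.

**Proposition 4.1.** *There is a separable reflexive $X$ with $\mathrm{Sz}(X^*)>\alpha$ and the following property. For every $\varepsilon\in(0,1]$ there are $Y_\varepsilon\in\mathsf C_q$ and a bijection $\Phi:X\to Y_\varepsilon$ such that $\Phi$ and $\Phi^{-1}$ are $(32,\varepsilon)$-maps, uniformly continuous on bounded sets.*

*Proof.* Let $\Gamma=\Gamma_\alpha$. Choose $p_s\in(1,q]$ so that the numbers $\varepsilon_s=1-1/p_s$ are summable over $\Gamma$. We work with finitely supported functions and complete at the end. All recursions run from the leaves to the root.

Write
$$[a]_s=\Big(\sum_n|a(sn)|^{p_s}\Big)^{1/p_s},$$
with $[a]_s=0$ at terminal nodes. For $a,b\ge0$,
$$[a+b]_s\ge([a]_s^{p_s}+[b]_s^{p_s})^{1/p_s}\ge2^{-\varepsilon_s}([a]_s+[b]_s)\ge(1-\varepsilon_s)([a]_s+[b]_s).\tag{4.1}$$

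Put $\partial a(s)=a(s)-[a]_s$, and let $\mathcal K$ be the convex cone of finitely supported $a$ with $\partial a\ge0$. Its members are nonnegative and nonincreasing along branches. The map $\partial:\mathcal K\to c_{00}(\Gamma)^+$ is a bijection. Its inverse $N$ is given by $Nu(s)=u(s)+[Nu]_s$.

**Step 1: the AUC model.** Let $L$ be the completion of $c_{00}(\Gamma)$ under the lattice norm $\|u\|_L=N|u|(\emptyset)$. Then $\|u\|_L\le\|u\|_1$. Each map $u\mapsto N|u|(s)$ is a seminorm dominated by $\|\cdot\|_L$. Moreover,
$$L=\mathbb R\oplus_1\Big(\bigoplus_nL_{(n)}\Big)_{\ell_{p_\emptyset}},$$
where $L_{(n)}$ is the corresponding space on $\Gamma((n))$. By induction and Lemma 2.2, $L\in\mathsf C_q$.

**Step 2: the space $X$.** For $x\in c_{00}(\Gamma)$, define
$$a_x(s)=\max\big([a_x]_s,\,[b_x]_s+x(s)\big),\qquad b_x(s)=\max\big([b_x]_s,\,[a_x]_s-x(s)\big).\tag{4.2}$$
Then $a_x,b_x\in\mathcal K$, $x=a_x-b_x$ and $b_x=a_{-x}$.

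By induction on the nodes, every decomposition $x=a-b$ with $a,b\in\mathcal K$ satisfies $a\ge a_x$ and $b\ge b_x$. In particular, $a_{x+y}\le a_x+a_y$. Hence
$$\|x\|=a_x(\emptyset)+b_x(\emptyset)=\min\{a(\emptyset)+b(\emptyset):x=a-b,\ a,b\in\mathcal K\}$$
is a norm dominating $\|x\|_\infty$. Let $X$ be the completion.

The number $\sigma=[a_x+b_x]_\emptyset$ is the $\ell_{p_\emptyset}$-sum of the corresponding norms of the restrictions $x|_{\Gamma((n))}$. From (4.2),
$$\max(|x(\emptyset)|,\sigma)\le\|x\|\le|x(\emptyset)|+2\sigma.$$
Induction shows that $X$ is reflexive.

The indicator $w_s$ of $\{u:u\preceq s\}$ belongs to $\mathcal K$ and has norm 1. We have $w_{sn}-w_s=e_{sn}$, so $1\le\|e_{sn}\|\le2$. For finitely supported $c\ge0$, the function $\sum_nc_ne_{sn}+\|c\|_{p_s}w_s$ belongs to $\mathcal K$. Thus
$$\Big\|\sum_nc_ne_{sn}\Big\|\le2\|c\|_{p_s}.$$
Since $p_s>1$, the sequence $(e_{sn})_n$ is weakly null. Lemma 2.1 gives $\mathrm{Sz}(X^*)>\alpha$.

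**Step 3: an almost additive bijection.** Define
$$Dx(s)=\partial a_x(s)-\partial b_x(s)=x(s)-[a_x]_s+[b_x]_s.$$
By (4.2), $\partial a_x=(Dx)^+$ and $\partial b_x=(Dx)^-$. Conversely, the pair $Nu^+,Nu^-$ satisfies (4.2) for $x=Nu^+-Nu^-$. Hence $D$ is a positively homogeneous bijection of $c_{00}(\Gamma)$, with
$$D^{-1}u=Nu^+-Nu^-,\qquad \|Dx\|_L\le\|x\|\le2\|Dx\|_L.\tag{4.3}$$

If $c=c_1+c_2+c_3$ with $c_i\in\mathcal K$, then (4.1) gives
$$0\le\partial c(s)-\sum_i\partial c_i(s)\le2\varepsilon_sc(\emptyset).$$
Apply this to both decompositions
$$c=a_x+b_y+b_{x-y}=b_x+a_y+a_{x-y}.$$
Since $2c(\emptyset)=\|x\|+\|y\|+\|x-y\|\le2R$, we obtain
$$|Dx(s)-Dy(s)-D(x-y)(s)|\le2\varepsilon_sR.\tag{4.4}$$

**Step 4: leaving finitely many coordinates unchanged.** Let $F\subset\Gamma$ be finite, nonempty and closed under predecessors. Put $\varepsilon_F=\sum_{s\notin F}\varepsilon_s$, which can be made arbitrarily small. Let $P_F$ be restriction to $F$, and let $Q_F=I-P_F$. Since $P_F\mathcal K\subset\mathcal K$, the projection $P_F$ is contractive on $X$. Define
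$$Y_F=P_FX\oplus_1Q_FL\in\mathsf C_q,\qquad \Phi_Fx=(P_Fx,Q_FDx).$$

The values of $Dx$ and $D^{-1}u$ at $s$ depend only on the restrictions of $x$ and $u$ to $\Gamma(s)$. So $\Phi_F$ is a bijection on finitely supported vectors, with inverse $(v,u)\mapsto v+Q_FD^{-1}u$. By (4.3) and $\|Q_F\|_{X\to X}\le2$,
$$\tfrac14\|x\|\le\|\Phi_Fx\|\le2\|x\|.$$
By (4.4), $\|\Phi_Fx-\Phi_Fy-\Phi_F(x-y)\|\le2\varepsilon_FR$. Therefore
$$\|\Phi_Fx-\Phi_Fy\|\le2\|x-y\|+2\varepsilon_FR,\qquad \|x-y\|\le4\|\Phi_Fx-\Phi_Fy\|+8\varepsilon_FR.\tag{4.5}$$
Thus $\Phi_F^{\pm1}$ are $(32,\varepsilon)$-maps when $\varepsilon_F\le\varepsilon$.

**Step 5: uniform continuity.** The functions $x\mapsto[a_x]_s$ and $x\mapsto[b_x]_s$ are sublinear and bounded by $\|x\|$. So each coordinate of $D$ is 3-Lipschitz on $X$. Each coordinate of $D^{-1}$ is 2-Lipschitz on $L$, by Step 1 and (4.3).

For every finite subtree $G$, (4.5) now gives
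$$\|Dx-Dy\|_L\le(3|G|+2)\|x-y\|+2\varepsilon_GR,$$
$$\|x-y\|\le(16|G|+4)\|Dx-Dy\|_L+8\varepsilon_GR.$$
As $\varepsilon_G$ is arbitrarily small, $D^{\pm1}$ are uniformly continuous on bounded sets. The same holds for $\Phi_F^{\pm1}$, which therefore extend to mutually inverse maps between the completions. ∎

The remaining step is a form of Ribe's absorption argument [R2], developed by Kalton [K2]. We prove the version needed here.

**Lemma 4.2.** *Let $\Phi_n:X\to Y_n$, $n\ge1$, be bijections such that $\Phi_n^{\pm1}$ are $(C,4^{-n})$-maps, uniformly continuous on bounded sets. Then $Y=(\bigoplus_n(Y_n\oplus_qY_n))_{\ell_q}$ is uniformly homeomorphic to $Z=X\oplus_qX\oplus_qY$.*

*Proof.* Put $E=X\oplus_qX$ and $\Psi_n=\Phi_n\oplus\Phi_n$. The swap of the two factors of $E\oplus E=X^4$ is given by a matrix in $SO(4)$. Choose a smooth path $U_\theta$, $0\le\theta\le1$, in $SO(4)$ from the identity to this swap.

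For $z=(e,y_1,y_2,\dots)\in Z$ and $t=n+\theta$, put $(u,v)=U_\theta(e,\Psi_n^{-1}y_n)$ and
$$H_tz=\big(y_1,\dots,y_{n-1},\Psi_nu,\Psi_{n+1}v,\Psi_{n+2}\Psi_{n+1}^{-1}y_{n+1},\Psi_{n+3}\Psi_{n+2}^{-1}y_{n+2},\dots\big).$$
The definitions agree at integer $t$, and each $H_t:Z\to Y$ is a positively homogeneous bijection.

We can write $H_t=B_n\widetilde U_\theta A_n$. Here $\widetilde U_\theta$ is linear, while $A_n$ and $B_n$ apply $\Psi_j^{-1}$ and $\Psi_j$, $j\ge n$, coordinatewise. The maps $A_n^{\pm1},B_n^{\pm1}$ are $(C,4^{-n})$-maps, assuming $C\ge1$. They are also uniformly continuous on bounded sets: any finitely many coordinates are, and the part with $j\ge m$ is a $(C,4^{-m})$-map.

Let $J_t$ denote either $H_t$ or $H_t^{-1}$. It follows that $(t,z)\mapsto J_tz$ is uniformly continuous on bounded sets. For a constant $C_1$ we also have $C_1^{-1}\|z\|\le\|J_tz\|\le C_1\|z\|$, and for $t\ge t'\ge1$,
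$$\|J_tz-J_{t'}z'\|\le C_1\Big(\|z-z'\|+(t-t'+4^{-t'})(\|z\|+\|z'\|)\Big).\tag{4.6}$$
For $t-t'\le1$, this follows from the factorization, after splitting at an integer if necessary. For $t-t'>1$, it follows from the norm bound.

Normalize by $\widehat J_tz=\|z\|J_tz/\|J_tz\|$ and $\widehat J_t0=0$. The normalizations of $H_t$ and $H_t^{-1}$ preserve norms and are mutually inverse. Moreover,
$$\|\widehat J_tz-\widehat J_{t'}z'\|\le\|z-z'\|+2C_1\|J_tz-J_{t'}z'\|.$$

Put $\tau(r)=\max(1,\log_2r)$ and $f(z)=\widehat J_{\tau(\|z\|)}z$. The two choices of $J$ give mutually inverse maps, each uniformly continuous on bounded sets. If $\|z\|\ge\|z'\|=r\ge2$ and $\|z-z'\|\le1$, then (4.6) gives
$$\|f(z)-f(z')\|\le C_2\big(\|z-z'\|+1/r\big).$$
Hence both maps are uniformly continuous on the whole space. ∎

Apply Lemma 4.2 to the spaces of Proposition 4.1. Then $Y\in\mathsf C_q$, while $Z$ is separable, reflexive and contains $X$ as a complemented subspace. So $\mathrm{Sz}(Z^*)>\alpha$. This proves Theorem B. ∎

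## 5. Proof of Theorem C

Say that $X$ is *uniformly weakly Banach–Saks* if for each $\eta>0$ there is $m$ with the following property. Every weakly null sequence in $B_X$ has a subsequence in which all averages of $m$ distinct terms have norm at most $\eta$.

**Proposition 5.1.** *Let $X$ be separable, reflexive and uniformly weakly Banach–Saks. If $X$ coarse Lipschitz embeds into a reflexive AUC space $Y$, then $X$ is AUC-able.*

*Proof.* After rescaling, the embedding $f$ satisfies $\|f(x)-f(y)\|\le M\|x-y\|+M$ for all $x,y$, and $\|f(x)-f(y)\|\ge\|x-y\|$ when $\|x-y\|\ge1$.

Suppose $\mathrm{Sz}(X^*)>\omega$. For some $\theta>0$, all finite $\theta$-derived sets $K_j$ of $B_X$ are nonempty. The weak topology on $B_X$ is metrizable. So each $v\in K_{j+1}$ is a weak limit of vectors $v_n\in K_j$ with $\|v_n-v\|>\theta/2$. Passing to a subsequence, we can make $(v_n)$ $\theta/3$-separated.

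There is $\gamma>0$ such that every $\theta/3$-separated sequence $(y_n)\subset2MB_Y$ with weak limit $y$ satisfies
$$\limsup\|y_n\|\ge\|y\|+3\gamma.\tag{5.1}$$
Indeed, if $\|y\|\le\theta/12$, use $\limsup\|y_n\|\ge\theta/6$. Otherwise the gain is at least $\frac\theta{12}\bar\delta_Y\big(\frac\theta{12M}\big)$.

Take $m$ corresponding to $\eta=\gamma/(4M)$. For $t\ge\max(1,3/\theta,2M/\gamma)$, put
$$\lambda_j(t)=\sup\big\{t^{-1}\|f(x+tv)-f(x)\|:x\in X,\ v\in K_j\big\}\in[0,2M].$$
We claim that
$$\lambda_{j+1}(mt)\le\lambda_j(t)-\gamma.\tag{5.2}$$

Fix $x\in X$ and $v\in K_{j+1}$, and let $y^*\in B_{Y^*}$ norm $f(x+mtv)-f(x)$. Choose $(v_n)$ as above, with all its $m$-term averages within $2\eta$ of $v$.

Put $x_0=x$. Given $x_{i-1}$, the sequence
$$t^{-1}\big(f(x_{i-1}+tv_n)-f(x_{i-1})\big),\qquad n\in\mathbb N,$$
is $\theta/3$-separated and bounded by $\lambda_j(t)$. By reflexivity and (5.1), infinitely many of its terms have $y^*$-value at most $\lambda_j(t)-2\gamma$. Choose such an index $n_i$, larger than the preceding ones, and put $x_i=x_{i-1}+tv_{n_i}$.

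Then $\|x_m-x-mtv\|\le2\eta mt$. Telescoping gives
$$\|f(x+mtv)-f(x)\|\le mt(\lambda_j(t)-2\gamma)+2M\eta mt+M\le mt(\lambda_j(t)-\gamma).$$
This proves (5.2). Iterating, we get $0\le\lambda_k(m^kt)\le2M-k\gamma$ for all $k$, a contradiction. ∎

**Proof of Theorem C.** Suppose $X$ coarse Lipschitz embeds into a separable reflexive AUC space $Y$ of type $r>1$. Then $X$ is separable. By Ribe's theorem ([R1]; see [BL]), $X$ is crudely finitely representable in $Y$, so it has type $r$. A space of nontrivial type that coarsely embeds into a reflexive space is reflexive [K1, §4].

For each $m$, a weakly null sequence in $B_X$ has a subsequence that is either norm null or has all its $m$-term subfamilies 3-unconditional. In the second case, type $r$ bounds the $m$-term averages by $Cm^{1/r-1}$. So Proposition 5.1 applies. ∎

## 6. Proof of Theorem D

We use the terminology of [BLMS2] for spreading models and asymptotic models. Besides Rosenthal's $\ell_1$ theorem and the Nash-Williams theorem for thin families, we need four results.

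* **[BLS, Corollary 3.2].** If a normalized weakly null sequence in $X$ has a spreading model not equivalent to the $c_0$ basis, then $\mathsf Q$ coarsely embeds into $X$.
* **[AOST, Proposition 3.2].** Take countably many spreading models of normalized weakly null sequences in $X$, and constants $C_j>0$ with $\sum C_j^{-1}<\infty$. Then some seminormalized weakly null sequence in $X$ has a spreading model that $C_j$-dominates the $j$-th one, for every $j$.
* **[FOSZ, Theorem 4.6].** If $X$ is separable, does not contain $\ell_1$, and all asymptotic models of its normalized weakly null arrays are equivalent to the $c_0$ basis, then $X$ is asymptotic-$c_0$.
* **Elton's theorem** (see [DOSZ]). There is a constant $\kappa$ such that every normalized weakly null sequence has a subsequence $(z_n)$ with $\|\sum_{n\in S}z_n\|\le\kappa\|\sum_nc_nz_n\|$ whenever $(c_n)$ is finitely supported, $|c_n|\le1$, and $c_n=1$ on $S$.

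Let $X$ be separable and not asymptotic-$c_0$. Since $\mathsf Q\subset\ell_1$, we may assume that $X$ does not contain $\ell_1$. By the first result, we may assume that all spreading models of normalized weakly null sequences are equivalent to the $c_0$ basis.

Their partial sums are then uniformly bounded. Otherwise, choose the $j$-th model to have a partial sum of norm greater than $4^j$, and apply the second result with $C_j=2^j$.

A finite set $S$ is *Schreier* if $|S|\le\min S$. We conclude that there is $K$ such that

$(*)$ every weakly null sequence in $B_X$ has a subsequence $(z_n)$ with $\|\sum_{n\in S}z_n\|\le K$ for all Schreier sets $S$.

### Step 1: an upper estimate

*There is $K_1$ such that, for every $m$, every normalized weakly null sequence has a subsequence satisfying*
$$\Big\|\sum_{n\in S}c_nz_n\Big\|\le K_1\max|c_n|\tag{6.1}$$
*whenever $S$ is a union of at most $m$ successive Schreier sets.*

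Pass to a subsequence satisfying $(*)$ and Elton's conclusion. Let $\mathcal B$ be the thin family of unions of exactly $m$ successive maximal Schreier sets. Call $S\in\mathcal B$ *good* if $\|\sum_{n\in S}z_n\|\le2\kappa K^2$.

Every infinite set contains a good set. To see this, choose successive maximal Schreier subsets $W_j$ of it, and put $w_j=\sum_{n\in W_j}z_n$. By Rosenthal's theorem, we may assume that $(w_j)$ is weakly Cauchy. By $(*)$, some $m$ of the vectors $w_{2j}-w_{2j+1}$ have a sum of norm at most $2K^2$. Elton's inequality shows that the union of the corresponding sets $W_{2j}$ is good.

By Nash-Williams, there is an infinite set $\mathbb M$ all of whose subsets in $\mathcal B$ are good. Every union of at most $m$ successive Schreier subsets of $\mathbb M$ is contained in such a subset: append a tail of $\mathbb M$ and split greedily into maximal Schreier sets. Elton's inequality and convexity give (6.1) on $\mathbb M$, with $K_1=4\kappa^2K^2$.

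Moving the elements of a Schreier set to the right keeps it Schreier. So (6.1) survives relabelling and passage to further subsequences.

### Step 2: an array with well-localized functionals

By [FOSZ], some normalized weakly null array has an asymptotic model $(e_j)$ not equivalent to the $c_0$ basis. This model is suppression unconditional, so we can choose $r_l$ with $\|e_1+\dots+e_{r_l}\|>l+1$.

List the rows of the array, with repetitions, in the order
$$r_1,\dots,1,\quad r_2,\dots,1,\quad\dots$$
Replace the $i$-th listed row by a subsequence $(z_n^i)_n$ satisfying (6.1) with $m=4^{i+1}$. Let $i(l,j)$ be the position of the original row $j$ in the $l$-th group. Thus $i(l,1)>\dots>i(l,r_l)$ and $i(l,1)\ge l$.

*After passing to a common subsequence of the columns, the following holds. Whenever $i(l,1)\le t_1<\dots<t_{r_l}$, there is $x^*\in2B_{X^*}$ with*
$$x^*\Big(\sum_jz_{t_j}^{i(l,j)}\Big)\ge l,\qquad |x^*(z_t^i)|\le3\cdot8^{-t}\quad\big(i\le t,\ t\notin\{t_1,\dots,t_{r_l}\}\big).\tag{6.2}$$

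This is an array version of Odell's Schreier unconditionality. For an increasing $r_l$-tuple $\bar n$, put $\nu^l(\bar n)=\|\sum_jz_{n_j}^{i(l,j)}\|$, and let $u^l(\bar n)\in B_{X^*}$ norm this sum. For shorter tuples, define $\nu^l$ and $u^l$ by taking limits in the next variable along a fixed free ultrafilter, using the weak\* topology for $u^l$. Then $\nu^l(\emptyset)>l+1$.

Choose $\mu_1<\mu_2<\cdots$ so that the three quantities
$$|u^l(\bar n)(z_{\mu_t}^i)|,\qquad \big|\big(u^l(\bar n,\mu_t)-u^l(\bar n)\big)(z_{\mu_{t'}}^i)\big|,\qquad |\nu^l(\bar n,\mu_t)-\nu^l(\bar n)|$$
are at most $8^{-t}$ whenever they are defined, $l,i\le t$, $t'<t$, and $\bar n\subset\{\mu_1,\dots,\mu_{t-1}\}$. At each stage there are finitely many conditions, and each holds on a set in the ultrafilter.

Relabel $\mu_t$ as $t$, and put $x^*=u^l(t_1,\dots,t_{r_l})-u^l(\emptyset)$. The first and third conditions give $x^*(\sum_jz_{t_j}^{i(l,j)})\ge l+1-\frac27$.

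For the second assertion in (6.2), let $j$ be the number of indices among $t_1,\dots,t_{r_l}$ that are below $t$. The functional $u^l(t_1,\dots,t_j)-u^l(\emptyset)$ vanishes if $j=0$. Otherwise it contributes at most $2\cdot8^{-t}$, by the first condition. The remaining telescoping differences contribute at most $\sum_{t'>t}8^{-t'}$, by the second. This proves (6.2).

### Step 3: the embedding

As in Lemma 3.1, late coordinates will record early ones. For $A\in\mathsf Q$, let $\mathrm{rk}_A(a)=|A\cap(a,\infty)|$.

Consider the pairs $(i,\sigma)$ with $\emptyset\ne\sigma\in\mathsf Q$ and $1\le i\le\max\sigma$. There are $a2^{a-1}\le4^a$ pairs with $\max\sigma=a$. Choose an injection $\pi$ that sends these pairs into $[4^a,2\cdot4^a)$, for every $a$. These intervals are successive Schreier sets, and $\pi(i,\sigma)\ge i$.

With $a=\max\sigma$, put $\varphi_{i,\sigma}(A)=0$ if $a\notin A$. If $a\in A$, put
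$$\varphi_{i,\sigma}(A)=\Big(1-4^{-i}\big|\mathrm{rk}_A(a)-2\cdot4^i\big|-4^{-i}\big|(A\cap[1,a])\triangle\sigma\big|\Big)_+.$$
Define the finite sum
$$f(A)=\sum_{i,\sigma}\varphi_{i,\sigma}(A)\,z^i_{\pi(i,\sigma)}.$$

*Upper estimate.* Let $B=A\cup\{b\}$ with $b\notin A$. A nonzero value $\varphi_{i,\sigma}(A)$ requires $a\in A$ and
$$4^i<\mathrm{rk}_A(a)<3\cdot4^i.\tag{6.3}$$
So the $i$-th row of $f(A)-f(B)$ is supported on at most $4^{i+1}$ of our intervals, and (6.1) applies to it.

If $a\ne b$, the coefficient $\varphi_{i,\sigma}$ changes by at most $4^{-i}$. Coefficients with $a=b$ are nonzero in at most one row, since the ranges (6.3) are disjoint. Hence
$$\|f(A)-f(B)\|\le K_1\Big(1+\sum_i4^{-i}\Big)=\tfrac43K_1.$$
Thus $f$ is Lipschitz.

*Lower estimate.* Fix $l$ and put $I=i(l,1)$. Suppose that $|A\triangle B|\ge6\cdot4^I$ and, say, $|A|\ge|B|$. Then $|A|\ge3\cdot4^I$.

For $i\le I$, let $a_i\in A$ have rank $2\cdot4^i$, and put $\sigma_i=A\cap[1,a_i]$. Then $a_i\ge4^I$ and $\varphi_{i,\sigma_i}(A)=1$. Also $\varphi_{i,\sigma_i}(B)=0$, since otherwise
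$$|A\triangle B|\le|\sigma_i\triangle(B\cap[1,a_i])|+\mathrm{rk}_A(a_i)+\mathrm{rk}_B(a_i)<4^i+2\cdot4^i+3\cdot4^i.$$

The numbers $a_i$ decrease with $i$. So the columns $t_j=\pi(i(l,j),\sigma_{i(l,j)})$ increase with $j$, and they exceed $I$. Take $x^*$ from (6.2). All coefficients of $f(A)-f(B)$ lie in $[-1,1]$, and each column is used by at most one pair. Therefore
$$2\|f(A)-f(B)\|\ge x^*(f(A)-f(B))\ge l-3\sum_t8^{-t}>l-1.$$
Since $l$ was arbitrary, $f$ is a coarse embedding.

This proves the first assertion of Theorem D, and hence (1)⇒(2). The implication (2)⇒(3) is immediate. The map $\bar m\mapsto\{(i,m_i):i\le k\}$ embeds $\mathsf H_k$ isometrically into $\mathsf J_k$, giving (3)⇒(4).

Finally, suppose that $X$ is reflexive and asymptotic-$c_0$. By [BLMS1], there is $C$ such that every Lipschitz map $f:\mathsf H_k\to X$ satisfies $\operatorname{diam}f([\mathbb M]^k)\le C\,\mathrm{Lip}(f)$ for some infinite $\mathbb M$. Since $[\mathbb M]^k$ has diameter $k$, this gives (4)⇒(1). ∎

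## References

[Ah] I. Aharoni, *Every separable metric space is Lipschitz equivalent to a subset of $c_0^+$*, Israel J. Math. 19 (1974).

[AOST] G. Androulakis, E. Odell, Th. Schlumprecht, N. Tomczak-Jaegermann, *On the structure of the spreading models of a Banach space*, Canad. J. Math. 57 (2005).

[AD] S. Argyros, P. Dodos, *Genericity and amalgamation of classes of Banach spaces*, Adv. Math. 209 (2007).

[B+] F. Baudier, R. Causey, S. Dilworth, D. Kutzarova, N. L. Randrianarivony, Th. Schlumprecht, S. Zhang, *On the geometry of the countably branching diamond graphs*, J. Funct. Anal. 273 (2017).

[BKL] F. Baudier, N. Kalton, G. Lancien, *A new metric invariant for Banach spaces*, Studia Math. 199 (2010).

[BL] F. Baudier, G. Lancien, *Asymptotic and nonlinear geometries of Banach spaces and their interactions*, Cours Spécialisés 33, Soc. Math. France; arXiv:2512.00817.

[BLMS1] F. Baudier, G. Lancien, P. Motakis, Th. Schlumprecht, *A new coarsely rigid class of Banach spaces*, J. Inst. Math. Jussieu 20 (2021).

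[BLMS2] F. Baudier, G. Lancien, P. Motakis, Th. Schlumprecht, *The geometry of Hamming-type metrics and their embeddings into Banach spaces*, arXiv:2004.04805.

[BLS] F. Baudier, G. Lancien, Th. Schlumprecht, *The coarse geometry of Tsirelson's space and applications*, J. Amer. Math. Soc. 31 (2018).

[DOSZ] S. Dilworth, E. Odell, Th. Schlumprecht, A. Zsák, *Partial unconditionality*, Houston J. Math. 35 (2009).

[F1] A. Fovelle, *Hamming graphs and concentration properties in non-quasi-reflexive Banach spaces*, arXiv:2106.04297.

[F2] A. Fovelle, *Asymptotic smoothness, concentration properties in Banach spaces and applications*, arXiv:2311.15900.

[FOSZ] D. Freeman, E. Odell, B. Sarı, B. Zheng, *On spreading sequences and asymptotic structures*, Trans. Amer. Math. Soc. 370 (2018).

[GKL] G. Godefroy, N. Kalton, G. Lancien, *Szlenk indices and uniform homeomorphisms*, Trans. Amer. Math. Soc. 353 (2001).

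[GLZ] G. Godefroy, G. Lancien, V. Zizler, *The non-linear geometry of Banach spaces after Nigel Kalton*, Rocky Mountain J. Math. 44 (2014).

[K1] N. Kalton, *Coarse and uniform embeddings into reflexive spaces*, Q. J. Math. 58 (2007).

[K2] N. Kalton, *Examples of uniformly homeomorphic Banach spaces*, Israel J. Math. 194 (2013).

[K3] N. Kalton, *Uniform homeomorphisms of Banach spaces and asymptotic structure*, Trans. Amer. Math. Soc. 365 (2013).

[KR] N. Kalton, N. L. Randrianarivony, *The coarse Lipschitz geometry of $\ell_p\oplus\ell_q$*, Math. Ann. 341 (2008).

[KOS] H. Knaust, E. Odell, Th. Schlumprecht, *On asymptotic structure, the Szlenk index and UKK properties in Banach spaces*, Positivity 3 (1999).

[R1] M. Ribe, *On uniformly homeomorphic normed spaces*, Ark. Mat. 14 (1976).

[R2] M. Ribe, *Existence of separable uniformly homeomorphic nonisomorphic Banach spaces*, Israel J. Math. 48 (1984).
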